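# Frege is polynomially equivalent to the noncommutative Ideal Proof System

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Tzameret and Wang characterized Frege proofs as noncommutative arithmetic formulas, with a quasi-polynomial loss in one direction. We remove the loss. The proof preserves depth, and so also gives polynomial characterizations of AC⁰[2]-Frege, AC⁰[6]-Frege and TC⁰-Frege. With branching programs in place of formulas, the algebraic system is equivalent to Frege extended by the matrix powering axiom of Cook and Fontes. For branching programs, letting a constant number of groups of variables commute with one another saves at most a polynomial amount.

## 1. Introduction

Let $\varphi$ be a CNF in variables $X$. Let $\mathbb F\langle X\rangle$ be the ring of noncommutative polynomials, and write $[a,b]=ab-ba$ and $\beta(a)=a^2-a$. The list $\Phi$ of *axioms* consists of:

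- for each clause, the product of $1-x$ for its positive literals and $x$ for its negative literals, in their order of occurrence;
- the Boolean axioms $\beta(x)$;
- the commutators $[x,x']$.

A *derivation* of $g\in\mathbb F\langle X\rangle$ is a noncommutative polynomial $D(X,y)$, with one placeholder $y_i$ for each axiom, such that
$$D(X,0)=0,\qquad D(X,\Phi)=g \qquad\text{in }\mathbb F\langle X\rangle. \tag{1}$$
A *refutation* is a derivation of $1$. In the noncommutative Ideal Proof System, *nc-IPS*, refutations are written as formulas. The system was introduced in [LTW], following the commutative IPS of Grochow and Pitassi [GP]. Its appeal is that exponential lower bounds for noncommutative formulas are known [N].

### Previous results

Li, Tzameret and Wang [LTW] proved in 2015 that nc-IPS over $\mathbb Q$ or $\mathbb F_p$ polynomially simulates Frege. Conversely, they converted a size-$s$ refutation over $\mathbb F_2$ into a Frege proof of size $s^{O(\log s)}$. Their bound is polynomial in special cases, such as logarithmic degree. The loss comes from homogenizing the formula. Whether the two systems are polynomially equivalent remained open.

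In 2026, Chatterjee, Chatterjee, Ghosal and Mukhopadhyay [CCGM] extended the quasi-polynomial simulation to partially commuting variables. Their September version treats two groups of variables that commute with each other.

At constant depth, commutative IPS in characteristic $p$ simulates AC⁰[p]-Frege [GP]. The converse simulations in [GP] assume short proofs of correctness for polynomial identity testing.

### New results

All systems are regarded as refutation systems for CNFs. *Polynomially equivalent* means that refutations can be translated in both directions in polynomial time.

**Theorem 1.** Over every fixed finite field, and over $\mathbb Z$, nc-IPS is polynomially equivalent to Frege.

Thus a family of CNFs needs superpolynomial Frege refutations if and only if its nc-IPS refutations need superpolynomial formulas. The strength of nc-IPS is also independent of the choice of finite field.

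**Theorem 2.** The systems in each row are polynomially equivalent. A refutation of fixed depth $d$ is translated into one of depth $O(d)$, and the polynomial may depend on $d$.

| Constant-depth nc-IPS over | Propositional system |
|---|---|
| $\mathbb F_2$ | AC⁰[2]-Frege |
| $\mathbb F_3$ or $\mathbb F_4$ | AC⁰[6]-Frege |
| any fixed $\mathbb F_q$ of characteristic $p$ | constant-depth Frege with counting modulo $p$ and modulo $q-1$ |
| $\mathbb Q$ | TC⁰-Frege |

The first two rows are instances of the third.

For the last result, refutations are written as algebraic branching programs (ABPs). Let Frege+Pow be Frege with the Cook–Fontes axiom for matrix powering over $\mathbb F_2$, defined in Section 6. Given a partition $X=X_1\sqcup\dots\sqcup X_k$, a *$k$-partite refutation* need satisfy (1) only after variables in different parts are allowed to commute.

**Theorem 3.** Over $\mathbb F_2$:

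1. nc-IPS with ABP refutations is polynomially equivalent to Frege+Pow.
2. For fixed $k$, a CNF with a $k$-partite ABP refutation of size $s$ has a noncommutative ABP refutation of size $s^{O_k(1)}$.

Theorem 3 also gives Frege refutations of size $s^{O_k(\log s)}$. That consequence overlaps with [CCGM], and I claim no priority for it. I do not obtain a polynomial Frege simulation for $k\ge2$, or for unbounded depth with arbitrary rational constants.

### Method and credit

Cook and Fontes [CF] capture linear algebra by one axiom, the recurrence for matrix powers. They reason in an abstract ring calculus and interpret it in weak Boolean theories, using parity over $\mathbb Z_2$ and counting over $\mathbb Z$. Our argument has a similar shape at the propositional level, and Theorem 3 uses their axiom.

Every noncommutative ABP identity follows from a powering recurrence by a short argument that uses nilpotence in place of homogeneity. For the matrix associated with a formula, the solution of the recurrence consists of products of subformulas. The powering axiom is then unnecessary, and no homogenization occurs.

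The span argument in Lemma 4 goes back to Schützenberger [S] and Raz–Shpilka [RS]. Constant matrices already serve as witnesses for homogeneous identities in [LTW]. Our linear system is a weighted version of Glushkov's position automaton [G], and our equational calculus follows Hrubeš–Tzameret [HT]. Section 7 adapts ideas from the algorithms in [W, IQS, ACM].

## 2. Conventions

Algebraic formulas have binary gates $+,\cdot$ and unbounded fan-in gates $\Sigma,\Pi$. Products are ordered. Size is the number of symbols, with constants in binary, and depth is nesting depth. The size of a refutation includes the size of $\varphi$.

Fix a Frege system with connectives $\bot,\top,\neg,\wedge,\vee,\to$, finitely many axiom schemes, and modus ponens. The choice is immaterial [R]. A refutation derives $\bot$ from the clauses.

For constant depth we add unbounded $\bigwedge,\bigvee$ and counting connectives $\#^m_\nu$. The formula $\#^m_\nu(\Gamma)$ says that the number of true entries of the list $\Gamma$ is congruent to $\nu$ modulo $m$. Modulus $0$ means equality. The additional axioms give the values on the empty list and the recursions
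$$\bigwedge(\Gamma,B)\leftrightarrow\bigwedge(\Gamma)\wedge B,\qquad \bigvee(\Gamma,B)\leftrightarrow\bigvee(\Gamma)\vee B,$$
$$\#^m_\nu(\Gamma,B)\leftrightarrow(\#^m_\nu(\Gamma)\wedge\neg B)\vee(\#^m_{\nu-1}(\Gamma)\wedge B). \tag{2}$$
A fixed modulus $m\ge2$ gives AC⁰[m]-Frege [BIKPRS]. Modulus $0$ gives TC⁰-Frege [BC].

Induction on the length of a list gives polynomial-size proofs that its count takes exactly one value. In TC⁰-Frege, counting modulo $m$ is a disjunction of exact counts. Its recursion (2) then has proofs of size polynomial in $m$ and the list, with constant additional depth.

We use one result of Buss [B]: in ordinary Frege, counting can be expressed by polynomial-size formulas whose defining recursions have polynomial-size proofs, constructible in polynomial time.

## 3. Short proofs of noncommutative identities

In this section $\mathbb F$ is finite, and running times are polynomial in the input size and $|\mathbb F|$.

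The lines of the calculus $\mathcal E$ are equations between algebraic formulas. Its rules say that equality is an equivalence relation respected by binary $+$ and $\cdot$. Its axioms are:

- all instances of the axioms of associative rings with $1$;
- the addition and multiplication tables of $\mathbb F$, and $cf=fc$ for $c\in\mathbb F$;
- $\Sigma()=0$, $\Pi()=1$, $\Sigma(\Gamma,g)=\Sigma(\Gamma)+g$ and $\Pi(\Gamma,g)=\Pi(\Gamma)\cdot g$.

Induction on list length gives polynomial-size proofs for substituting equals in a list, distributing a factor over a sum, and adding linear combinations term by term. These proofs use only a bounded number of layers of gates above the list entries. We use such steps freely.

For matrices $A_x$ and a word $w=x_1\cdots x_t$, put $A_w=A_{x_1}\cdots A_{x_t}$.

**Lemma 4.** Let $u=(u_0,\dots,u_N)$ be a row of formulas. Let $e$ be a constant row, $b$ a constant column, and $A_x$ ($x\in X$) strictly upper triangular constant matrices. Suppose $eA_wb=0$ for every word $w$. Then from the equations
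$$u=e+\sum_{x\in X}(uA_x)\,x \tag{3}$$
one can construct in polynomial time an $\mathcal E$-proof of $ub=0$. Its formulas have a bounded number of layers above the $u_j$, variables and constants.

*Proof.* Let $W_t$ be the span of the vectors $A_wb$ with $|w|=t$. Then $W_{t+1}=\sum_xA_xW_t$, and $W_{N+1}=0$ by triangularity. Put $B_0=\{b\}$. Choose a basis $B_{t+1}$ of $W_{t+1}$ among the vectors $A_x\lambda$ with $\lambda\in B_t$. This linear algebra involves only constants and is done outside the proof.

For $t=N,N-1,\dots,0$ we prove $u\lambda=0$ for every $\lambda\in B_t$. Write
$$A_x\lambda=\sum_{\mu\in B_{t+1}}c_{x,\mu}\,\mu.$$
Taking the $\lambda$-combination of (3) and collecting terms proves
$$u\lambda=e\lambda+\sum_x\sum_{\mu\in B_{t+1}}c_{x,\mu}\,(u\mu)\,x.$$
The constant $e\lambda$ is zero by hypothesis, and each equation $u\mu=0$ has already been proved. Hence $u\lambda=0$.

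There are $O(N^2)$ such steps. In each one, $u\lambda$ and $u\mu$ are written as linear combinations of the original $u_j$. So neither formula size nor depth accumulates. ∎

Call a formula *shallow over $f$* if it has a bounded number of layers of gates above subformulas of $f$, variables and constants. The bound is an absolute constant.

**Proposition 5.** If a formula $f$ computes $0$ in $\mathbb F\langle X\rangle$, one can construct in polynomial time an $\mathcal E$-proof of $f=0$ whose formulas are shallow over $f$.

*Proof.* Treat gates with no children as constants. Assign a list $\Gamma_g$ to every node $g$ of $f$:

- the root gets the empty list;
- a child of a sum gate gets its parent's list;
- the $i$-th child $g_i$ of a product gate $g$ gets $(\Gamma_g,g_1,\dots,g_{i-1})$.

Put $L_g=\Pi(\Gamma_g)$. The entries of $\Gamma_g$ are disjoint subformulas, so $L_g$ has size $O(|f|)$.

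Let $\ell_1,\dots,\ell_N$ be the variable leaves from left to right, with labels $z_1,\dots,z_N\in X$. Set
$$u_0=1,\qquad u_j=L_{\ell_j}\cdot z_j.$$

Traverse $f$ depth first, from left to right. On entering $g$ we prove an equation $L_g=u\alpha_g$. On leaving $g$ we prove an equation $L_g\cdot g=u\omega_g$. Here $\alpha_g$ and $\omega_g$ are constant columns, supported on $0$ and the indices of the variable leaves completed so far. Each equation follows from earlier ones by one of the following facts.

- At the root, $L_g=u_0$.
- At a constant leaf $c$, $L_g\cdot c=cL_g$.
- At the variable leaf $\ell_j$, $L_{\ell_j}\cdot z_j=u_j$.
- At a sum gate, $L_{g_i}=L_g$ and $L_g\cdot g=\sum_iL_{g_i}\cdot g_i$.
- At a product gate with $r$ children, $L_{g_1}=L_g$, $L_{g_{i+1}}=L_{g_i}\cdot g_i$ and $L_g\cdot g=L_{g_r}\cdot g_r$.

These facts have short shallow proofs by distributivity and associativity.

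We have now proved $u_j=(u\alpha_{\ell_j})z_j$ for $j\ge1$, where $\alpha_{\ell_j}$ is supported on indices below $j$. We have also proved $f=ub$, where $b=\omega_{\rm root}$.

Let $e=(1,0,\dots,0)$. Let column $j$ of $A_x$ be $\alpha_{\ell_j}$ if $j\ge1$ and $z_j=x$, and zero otherwise. The $A_x$ are strictly upper triangular, and the equations just proved give (3).

The calculus is sound in $\mathbb F\langle X\rangle$. Iterating (3) in that ring shows that
$$f=\sum_w(eA_wb)\,w.$$
Distinct words are linearly independent, so every $eA_wb$ is zero. Lemma 4 now proves $ub=0$, and hence $f=0$. ∎

**Corollary 6.** Given an nc-IPS refutation $C$, one can construct in polynomial time an $\mathcal E$-proof of $1=0$ from the hypotheses $\Phi_i=0$. Its formulas are shallow over $C(X,0)$ or $C(X,\Phi)$.

*Proof.* Proposition 5 gives $C(X,0)=0$ and $C(X,\Phi)-1=0$. The hypotheses give $C(X,\Phi)=C(X,0)$, gate by gate. ∎

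## 4. From nc-IPS to Frege

We interpret $\mathcal E$ over $\mathbb F=\mathbb F_q$ in propositional logic. Let $p$ be the characteristic. Fix a generator $\gamma$ of $\mathbb F^*$ and a basis of $\mathbb F$ over $\mathbb F_p$. Write $b^{(t)}\in\{0,\dots,p-1\}$ for the coordinates of $b\in\mathbb F$.

For each algebraic formula $g$ and each $a\in\mathbb F$, define a propositional formula $V_a(g)$, meaning "$g$ has value $a$".

- For a constant $c$, $V_a(c)$ is $\top$ if $a=c$ and $\bot$ otherwise.
- For a variable, $V_1(x)=x$, $V_0(x)=\neg x$, and all other $V_a(x)$ are $\bot$.
- For a binary gate, $V_a(g\circ h)=\bigvee_{b\circ c=a}(V_b(g)\wedge V_c(h))$.
- For $g=\Sigma(g_1,\dots,g_r)$, let $\Delta_t$ list $b^{(t)}$ copies of $V_b(g_i)$ for all $i,b$, in order of increasing $i$. Put $V_a(g)=\bigwedge_t\#^p_{a^{(t)}}(\Delta_t)$.
- For $g=\Pi(g_1,\dots,g_r)$, let $\Delta$ list $j$ copies of $V_{\gamma^j}(g_i)$ for all $i$ and $0\le j<q-1$, in order of increasing $i$. Put
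$$V_0(g)=\bigvee_iV_0(g_i),\qquad V_{\gamma^j}(g)=\neg V_0(g)\wedge\#^{q-1}_j(\Delta).$$
For $q=2$, omit the last conjunct.

The following statements have proofs of size polynomial in $q$ and the sizes of the translations, with constant additional depth.

1. Exactly one $V_a(g)$ holds.
2. $V_a(g)\wedge V_b(h)\to V_{a\circ b}(g\circ h)$.
3. $V_a(\Sigma(\Gamma))\wedge V_b(h)\to V_{a+b}(\Sigma(\Gamma,h))$, and likewise for $\Pi$ with $ab$.

Statement 1 follows by induction on $g$ and uniqueness of counts. Statement 2 is immediate. For statement 3, the assumption $V_b(h)$ determines the truth value of every entry appended to the lists. Apply the recursion axioms once for each appended entry.

Translate $f=g$ as $\bigwedge_a(V_a(f)\leftrightarrow V_a(g))$. Each axiom or rule of $\mathcal E$ involves a bounded number of formulas. Split into the $q^{O(1)}$ cases for their values. In each case, statements 1–3 reduce the step to a true fact about elements of $\mathbb F$.

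The translated Boolean and commutator hypotheses follow by cases on at most two variables. A clause implies its translated hypothesis, because a true literal makes a factor zero. The translation of $1=0$ yields $\bot$. So Corollary 6 produces a propositional refutation.

It remains to bound the translations. A gate of fan-in $r$ is translated by substituting the translations of its children into a formula of size $(q(r+1))^{O(1)}$. When counting connectives are available, this formula has constant depth. Let $s$ be the size of the refutation $C$.

**Fixed depth $d$, fixed finite field.** The formulas in Corollary 6 have depth $d+O(1)$. Their translations have polynomial size and depth $O(d)$, and use only the moduli $p$ and $q-1$.

**Fixed depth $d$, over $\mathbb Q$.** The denominators in $C$ have at most $s$ bits in total. So one of the first $s+1$ primes, say $p$, divides none of them. Reducing modulo $p$ gives a refutation over $\mathbb F_p$ with $p=s^{O(1)}$. Express counting modulo $p$ and $p-1$ by exact counting. The translations have size $s^{O(d)}$ and depth $O(d)$.

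**Unbounded depth.** Over $\mathbb Z$, first reduce modulo $2$. We may thus assume that $q$ is fixed. Make $C$ binary and balance it by Brent's method (see [HW, LTW]), as follows.

In a formula $f$ with $n$ leaves, choose a node $g$ with between $n/3$ and $2n/3$ leaves. Define $R_g$ like $L_g$, using right siblings. Then, as polynomials,
$$f=L_g\,g\,R_g+f|_{g=0}.$$
Each of the four formulas on the right has at most $2n/3+1$ leaves. Recursion gives a binary formula of depth $O(\log n)$ and polynomial size. This step takes place outside the proof.

After balancing, every path in a formula of Corollary 6 has $O(\log s)$ binary gates and $O(1)$ unbounded gates. Translate the latter using Buss's counting formulas. The size of a translation is at most
$$q^{O(\log s)}\,s^{O(1)}=s^{O(1)}.$$

This proves that the propositional systems simulate the algebraic ones in Theorems 1 and 2.

## 5. From Frege to nc-IPS

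For ordinary Frege over prime fields, this direction is due to [LTW]. We give a direct proof that also handles $\mathbb Z$, bounded depth and counting.

Derivations can be added, and multiplied on either side by formulas in $X$. Each identity below therefore tells us how to assemble a derivation. Write $g\equiv h$ when a derivation of $g-h$ has been assembled.

### Two tools

**Commutators.** The Leibniz rule gives
$$[f,g]=\sum_\ell L_\ell\,[z_\ell,g]\,R_\ell, \tag{4}$$
where $\ell$ ranges over the variable leaves of $f$ and $z_\ell$ is the label. Expanding $[z_\ell,g]$ in the same way derives $[f,g]$ from commutator axioms. The size is polynomial, and the depth exceeds that of $f$ and $g$ by a constant.

**Templates.** Suppose a fixed polynomial $h(t_1,\dots,t_c)$ vanishes on $\{0,1\}^c$. Modulo the $\beta(t_i)$ and $[t_i,t_j]$, it reduces to a multilinear commutative polynomial that vanishes on the cube, hence to zero. So $h(a_1,\dots,a_c)$ is derivable from a bounded number of copies of derivations of the $\beta(a_i)$ and $[a_i,a_j]$.

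### Translation

Replace any variables outside $X$ by $\bot$. Define $\widehat A$ by $\widehat x=x$, $\widehat\bot=0$, $\widehat\top=1$ and $\widehat{\neg A}=1-\widehat A$. Translate conjunctions as ordered products, and disjunctions and implications by De Morgan's laws. For a clause $A$, the polynomial $1-\widehat A$ is its axiom.

Now consider $\#^m_\nu(A_1,\dots,A_r)$, and put $a_j=\widehat{A_j}$.

- If $m$ is the characteristic, possibly $0$, put $c_0=0$, $\tau(t)=t+1$ and $\sigma_j=a_1+\dots+a_j$.
- If $m=q-1$, put $c_0=1$, $\tau(t)=\gamma t$ and $\sigma_j=\prod_{i\le j}(1+(\gamma-1)a_i)$.

Let $c_{i+1}=\tau(c_i)$. In both cases $c_i=c_j$ exactly when $i$ and $j$ are congruent modulo $m$. Also,
$$\sigma_0=c_0,\qquad \sigma_j=\sigma_{j-1}(1-a_j)+\tau(\sigma_{j-1})\,a_j.$$

Let $w_r(t)$ be the monic polynomial with one simple root at each element of $\{c_0,\dots,c_r\}$. Let $\delta_{r,\nu}$ be the polynomial of smaller degree whose value at $c_i$, for $0\le i\le r$, is $1$ if $i$ is congruent to $\nu$ and $0$ otherwise. Translate the counting formula as $\delta_{r,\nu}(\sigma_r)$. Over $\mathbb Q$, these polynomials and the quotients used below have coefficients of polynomial bit length.

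### Deriving $\beta(\widehat A)$

We use induction on $A$. For negation, $\beta(1-a)=\beta(a)$.

For products we have
$$\beta(ab)=\beta(a)b^2+a\beta(b)+a[b,a]b. \tag{5}$$
With $P_j=a_1\cdots a_j$ and $P_0=1$, iteration gives
$$\beta(P_r)=\sum_{j=1}^rP_{j-1}\bigl(\beta(a_j)+[a_j,P_{j-1}]a_j\bigr)\,a_{j+1}^2\cdots a_r^2.$$
Each $\beta(a_j)$ is used once. So without counting connectives, the derivation has polynomial size at every depth.

For counting, abbreviate $\sigma=\sigma_{j-1}$, $\sigma'=\sigma_j$, $a=a_j$, $\tau=\tau(\sigma)$ and $\eta=\tau-\sigma$. The polynomial
$$\varepsilon=[a,\sigma]+[a,\eta]a+\eta\beta(a)$$
is derivable. Direct expansion gives $a\sigma'=\tau a+\varepsilon$ and $(1-a)\sigma'=\sigma(1-a)-\varepsilon$. By induction on $n$,
$$(\sigma')^n-\sigma^n(1-a)-\tau^na=\sum_{i<n}(\tau^i-\sigma^i)\,\varepsilon\,(\sigma')^{n-1-i}.$$
Hence, for every univariate polynomial $h$,
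$$h(\sigma_j)\equiv h(\sigma_{j-1})(1-a_j)+h(\tau(\sigma_{j-1}))\,a_j. \tag{6}$$

Both $w_j(t)$ and $w_j(\tau(t))$ are divisible by $w_{j-1}(t)$. So (6) gives
$$w_j(\sigma_j)=w_{j-1}(\sigma_{j-1})U_j+E_j.$$
Here $E_j$ is derived by (6), and $U_j$ has a bounded number of layers above $\sigma_{j-1}$ and $a_j$. Since $w_0(\sigma_0)=0$,
$$w_r(\sigma_r)=\sum_{j=1}^rE_jU_{j+1}\cdots U_r\equiv0. \tag{7}$$
Finally, $w_r$ divides $\delta_{r,\nu}^2-\delta_{r,\nu}$, so (7) derives $\beta(\widehat A)$.

Each level of $A$ adds constant depth to this construction and increases its size at most polynomially. For $A$ of fixed depth $d$, we obtain polynomial size and depth $O(d)$.

### Axioms

If $A$ is an instance of a Frege axiom scheme, a template derives $1-\widehat A$. The same holds for the recursions of $\bigwedge$ and $\bigvee$, whose two sides have equal translations. The empty-list axioms translate to $1$.

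For (2), equations (6) and (7) give
$$\delta_{r+1,\nu}(\sigma_{r+1})\equiv\delta_{r,\nu}(\sigma_r)(1-a_{r+1})+\delta_{r,\nu-1}(\sigma_r)\,a_{r+1}.$$
This uses the fact that $\delta_{r+1,\nu}(t)-\delta_{r,\nu}(t)$ and $\delta_{r+1,\nu}(\tau(t))-\delta_{r,\nu-1}(t)$ vanish at the roots of $w_r$.

Regard the difference $g$ of the two sides, and $h=1-\widehat A$, as fixed polynomials in the translations of the four constituents of (2). On Boolean inputs, $g$ takes values in $\{0,\pm1\}$, and $g=0$ implies $h=0$. So a template derives $h(1-g^2)$. Adding $hg^2$ derives $h$.

### Assembling the refutation

Let the proof lines be $A_1,\dots,A_n=\bot$, and put $P_i=\widehat{A_1}\cdots\widehat{A_{i-1}}$. Since $\widehat{A_n}=0$,
$$1=\sum_{i=1}^nP_i(1-\widehat{A_i}). \tag{8}$$
We derive each summand separately. Clauses and axioms have been handled.

Suppose a line with translation $c$ follows by modus ponens from lines with translations $a$ and $b=1-a(1-c)$. Let $P$ be the product of the preceding translations. Then
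$$P(1-c)=P(1-a)(1-c)+P(1-b)a(1-c)+Pba(1-c).$$
A template derives $ba(1-c)$. Writing $P=UaW$, we also have
$$P(1-a)=-U\beta(a)W+Ua[a,W]\equiv0,$$
and likewise $P(1-b)\equiv0$.

No summand of (8) uses the derivation of another summand. So the total size is polynomial, and depth $d$ becomes $O(d)$. Without counting connectives, all coefficients are integers. All constructions take polynomial time. This completes the proofs of Theorems 1 and 2. ∎

## 6. Branching programs and matrix powering

An ABP is an acyclic graph with a source, a sink, and affine forms on its edges. It computes the sum, over source–sink paths, of the ordered products of labels. Equivalently, it computes $e(I-M)^{-1}b$, where $e,b$ are constant and $M$ is a strictly upper triangular matrix of affine forms. ABPs are closed, with polynomial overhead, under sums, iterated matrix products, substitution and truncation by degree.

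In this section the field is $\mathbb F_2$, and we include binary $\oplus$ among the Frege connectives. A *Frege+Pow* refutation chooses a square matrix $A$ of propositional formulas in $X$. It may use matrices $Y_0,\dots,Y_T$ of fresh variables, with the hypotheses
$$Y_0=I,\qquad Y_{t+1}=Y_tA\quad(t<T). \tag{9}$$
These are written entrywise using $\neg,\oplus,\wedge$, and count towards the size. As in [CF], several matrices can be combined into one block-diagonal matrix.

*Proof of Theorem 3(1).* Take an ABP with $N\times N$ matrix $M$, and use (9) with $A=M$ and $T=N$. We may reason in $\mathcal E$, reading $+$ as $\oplus$ and multiplication as $\wedge$.

Induction on $t$ proves $Y_t(i,j)=0$ for $j<i+t$, so $Y_N=0$. Thus the row of node values $u=e\sum_{t<N}Y_t$ provably satisfies $u=e+uM$. Write $M=M_0+\sum_xM_xx$ and $G=(I-M_0)^{-1}$. Then
$$u=eG+\sum_x(uM_xG)\,x.$$
Lemma 4 proves $ub=0$ whenever $e(I-M)^{-1}b$ is the zero polynomial.

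Given an ABP refutation $C$, apply this to programs for $C(X,0)$ and $C(X,\Phi)$. They are obtained by deleting each placeholder edge, or replacing it by a program for its axiom. The source has value $1$, so we can prove that the sink values are $0$ and $1$ respectively. The clauses imply that every inserted program contributes zero. Induction in topological order then shows that the two programs have equal values at their common nodes. This is a contradiction.

Conversely, apply Section 5 to a Frege+Pow refutation, treating the entries of the $Y_t$ as variables and (9) as additional axioms. Translate $\oplus$ as $+$, using
$$\beta(a+b)=\beta(a)+\beta(b)+[a,b]. \tag{10}$$
Now substitute $\widehat A^{\,t}$ for $Y_t$. Its entries have small ABPs, and the axioms (9) become zero. It remains to derive $[f,g]$ and $\beta(f)$ for ABPs $f,g$. We can then substitute those derivations for the new placeholders.

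Split edges so that all labels are variables or $1$. Let $p_v$ and $s_v$ be the polynomials computed in $f$ from the source to $v$ and from $v$ to the sink. The Leibniz rule reads
$$[f,g]=\sum_{v\xrightarrow{\ell}v'}p_v[\ell,g]s_{v'}. \tag{11}$$
Applying it also to $g$ derives the commutator.

By (5) and (10), at each node other than the source,
$$\beta(p_{v'})=\sum_{v\xrightarrow{\ell}v'}\beta(p_v)\ell^2+E_{v'},$$
where $E_{v'}$ has a small derivation from commutators and the $\beta(\ell)$. Hence $\beta(f)=\sum_vE_v\tilde s_v$, where $\tilde s_v$ is the program for $s_v$ with every label squared and $E_{\rm source}=0$. This is a polynomial-size ABP derivation. ∎

**Eliminating the axiom.** Frege simulates a size-$s$ Frege+Pow refutation in size $s^{O(\log s)}$. Replace $Y_t$ by formulas $Z_t$, where $Z_0=I$, $Z_1=A$ and $Z_t=Z_{\lfloor t/2\rfloor}Z_{\lceil t/2\rceil}$. Prove (9) by induction on $t$. The earlier instances and associativity give $Z_aZ_j=Z_{a+j}$ for $a+j\le t$. If $Z_{t+1}=Z_aZ_b$ is the defining product, then $Z_{t+1}=Z_aZ_{b-1}A=Z_tA$.

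## 7. Removing partial commutativity

Call $[x,x']$ a *cross commutator* if $x$ and $x'$ lie in different parts. The quotient of $\mathbb F\langle X\rangle$ by the cross commutators is
$$R(X)=\mathbb F\langle X_1\rangle\otimes\dots\otimes\mathbb F\langle X_k\rangle.$$

**Proposition 7.** Fix $k$, and let $\mathbb F$ be any finite field. If a size-$s$ ABP computes a polynomial $f$ that vanishes in $R(X)$, then $f$ has an ABP derivation from cross commutators with $s^{O_k(1)}$ nodes and edges.

This implies Theorem 3(2). For a $k$-partite refutation $C$, let $D_0$ and $D_1$ derive $C(X,0)$ and $C(X,\Phi)-1$. Then $C-C(X,0)+D_0-D_1$ is a noncommutative refutation.

### A rank lemma

Put $m=k-1\ge1$ and $X'=X_1\cup\dots\cup X_m$. A *point of dimension $d$* assigns to each $x\in X_i$, $i\le m$, a $d\times d$ matrix $P_x$ over an extension field $K$. This matrix acts on the $i$-th factor of $(K^d)^{\otimes m}$. For a matrix $H$ over $\mathbb F\langle X'\rangle$, let
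$$\rho_d(H)=d^{-m}\max_P\operatorname{rank}H(P).$$
The maximum is attained at the *generic point*, whose entries are independent commuting indeterminates.

The next lemma adapts the regularity and dimension reduction arguments of [IQS, ACM].

**Lemma 8.**

(a) $\rho_d(H)$ is an integer.

(b) If the entries of $H$ have ABPs of total size $S$, there is $d_0=O(mS)$ such that $\rho_d(H)\ge\rho_{d+1}(H)$ for all $d\ge d_0$.

*Proof.* (a) Let $E=\mathbb F(t_{ij}:1\le i\le m,\ j\in\mathbb Z/d)$. Let $\sigma_i$ cyclically shift the variables with first index $i$ and fix the others. Let $E_0$ be the common fixed field.

Form the skew polynomial ring over $E$ in commuting variables $u_i$, with $u_ia=\sigma_i(a)u_i$. Leading terms show that it is a domain. It is free of rank $d^{2m}$ over the central subring $E_0[u_1^d,\dots,u_m^d]$. Extend scalars to the fraction field $K_0$ of that subring. The result is a finite-dimensional domain, hence a division algebra $\mathcal D$.

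The $K_0$-subalgebra $\mathcal D_i$ generated by $u_i$ and the $t_{ij}$ is a cyclic algebra, so it is central simple of degree $d$. The $\mathcal D_i$ commute with one another. The multiplication map $\bigotimes_i\mathcal D_i\to\mathcal D$ is injective by simplicity, and bijective by dimension.

Identify $\mathcal D_i\otimes\overline{K_0}$ with $M_d(\overline{K_0})$. Since $K_0$ is infinite, $\mathcal D_i$ is Zariski dense in this matrix algebra. So the maximum rank is attained with $P_x\in\mathcal D_i$ for $x\in X_i$. At such a point, Gaussian elimination over $\mathcal D$ reduces $H(P)$ to $\operatorname{diag}(I_r,0)$ for some $r$. Its scalar rank is $rd^m$.

(b) Write $H=U(I-M)^{-1}V$, with $U,V$ constant and $M$ an $n_0\times n_0$ strictly upper triangular affine matrix. Put
$$L=\begin{pmatrix}I-M&V\\U&0\end{pmatrix},$$
padded with zeros to a square matrix of order $n=O(S)$. Then $\rho_d(L)=n_0+\rho_d(H)$.

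Take a point of dimension $d+1$ attaining $r=\rho_{d+1}(L)\ge1$. Delete the last row and column of each $P_x$. Since $L$ is affine, this deletes at most $nm(d+1)^{m-1}$ rows of $L(P)$ and equally many columns. For $d\ge2nm$, the remaining rank is at least
$$\Bigl(r-\frac{2nm}{d+1}\Bigr)(d+1)^m>(r-1)d^m.$$
By (a), $\rho_d(L)\ge r$. ∎

### Proof of Proposition 7

We use induction on $k$, for all finite fields at once. For $k=1$, the polynomial $f$ is zero. Let $k\ge2$, discard unused variables, and let $\xi$ range over $X_k$. Below, *small* means of size $s^{O_k(1)}$.

**Step 1: choose spanning columns.** Write
$$f=e\Bigl(I-M-\sum_\xi B_\xi\xi\Bigr)^{-1}b.$$
Here the matrices $M,B_\xi$ are strictly upper triangular of order $N$, $M$ is affine in $X'$, and the $B_\xi$ are constant. Set
$$T_\xi=(I-M)^{-1}B_\xi,\qquad v=(I-M)^{-1}b,\qquad T=\sum_\xi T_\xi\xi.$$
Then $f=\sum_{j<N}eT^jv$. Comparing coefficients of words $w$ in $X_k$ shows that $eT_wv=0$ in $R(X')$.

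All columns $T_wv$ have small ABPs, and they vanish for $|w|\ge N$. Choose a polynomially bounded $d$ that exceeds the threshold in Lemma 8(b) for every matrix with at most $1+N+N|X_k|$ such columns.

At the generic point of dimension $d$, each $T_wv$ becomes a block of $d^m$ columns of height $Nd^m$. By Lemma 8(a), adding a block that enlarges the span increases its dimension by at least $d^m$. So at most $N$ blocks span all the others. Let $H$ consist of the corresponding columns, and put
$$H^+=[\,H\mid v\mid T_\xi H\ (\xi\in X_k)\,].$$
Then $\rho_d(H)=\rho_d(H^+)$. Call this number $r$.

Choose a point $P$ with $\operatorname{rank}H(P)=rd^m$. This requires only that a minor of polynomial degree be nonzero. So $P$ exists over an extension $K$ of $\mathbb F$ of degree $O_k(\log s)$. We work over $K$ until the last step.

**Step 2: expand around $P$.** For each $x\in X_i$, $i\le m$, introduce variables $z^x_{ab}$, $1\le a,b\le d$, and place them in a part $Z_i$. Put $Z=Z_1\cup\dots\cup Z_m$. Define a matrix substitution $\theta$ by
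$$\theta(x)=P_x+(z^x_{ab})_{a,b}\ \text{ on the $i$-th tensor factor},\qquad \theta(\xi)=\xi I.$$
It maps each cross commutator to a matrix of cross commutators and zeros. Thus it preserves partially commutative identities.

Choose a submatrix $U$ of $\theta(H)$, of order $rd^m$, whose constant term $U_0$ is invertible. Let $J$ be its set of rows, and let $Q$ consist of the full columns of $\theta(H)$ passing through it. If $r=0$, these matrices are empty. A subscript $J$ denotes restriction to those rows. We claim that
$$\theta(H^+)=Q\,U^{-1}\theta(H^+)_J \tag{12}$$
as partially commutative power series in $Z$.

Fix a degree $D$. Let each $z\in Z_i$ act by left multiplication on $K\langle Z_i\rangle/(\text{degree}>D)$, using a separate tensor factor for each $i$. Pad with zeros to give the factors a common dimension $d'$. These operators are jointly nilpotent and commute across parts, so our power series can be evaluated on them.

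After reordering tensor factors, the value of $\theta(H^+)$ is the value of $H^+$ at a point of dimension $dd'$. By Lemma 8(b), its rank is at most $r(dd')^m$. The value of $U$ is an invertible submatrix of exactly that order. Its Schur complement is therefore zero, so (12) holds under this evaluation. Applying each entry to $1\otimes\dots\otimes1$ shows that all coefficients of degree at most $D$ agree. Since $D$ was arbitrary, (12) follows.

Now replace $U^{-1}$ by
$$\sum_{j\le N}(I-U_0^{-1}U)^jU_0^{-1}.$$
Equation (12) supplies matrices $c$ and $C_\xi$, with small ABPs, for the first two of the equations
$$\theta(v)=Qc,\qquad \theta(T_\xi)Q=QC_\xi,\qquad \theta(e)Q=0. \tag{13}$$
All three hold in $R(Z)$ up to degree $N$. The third follows from $eH=0$ in $R(X')$.

**Step 3: assemble the derivation.** Write $g\approx h$ if, entrywise, the part of $g-h$ of $Z$-degree at most $N$ has a small derivation from cross commutators in $Z\cup X_k$.

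Give each placeholder the $Z$-degree of its commutator. Truncating a derivation then truncates the polynomial it derives. Hence $\approx$ is preserved by polynomial-length sums and by multiplication by matrices with small ABPs.

The set $Z$ has $k-1$ parts. The induction hypothesis, applied to the truncated differences, gives (13) with $\approx$ in place of equality. Equation (11) gives $\xi Q\approx Q\xi$. With $C=\sum_\xi C_\xi\xi$, it follows that $\theta(T)Q\approx QC$. Moreover,
$$\theta(T)^jQ-QC^j=\sum_{i<j}\theta(T)^{j-1-i}\bigl(\theta(T)Q-QC\bigr)C^i.$$
Therefore
$$\theta(f)\approx\sum_{j<N}\theta(e)\theta(T)^jQc\approx\sum_{j<N}\theta(e)QC^jc\approx0.$$
Since $\deg f<N$, truncation does not change $\theta(f)$. So its entries have small derivations.

**Step 4: return to $X$ and $\mathbb F$.** Substitute $x-(P_x)_{aa}$ for $z^x_{aa}$, and $-(P_x)_{ab}$ for $z^x_{ab}$ when $a\ne b$. This sends $\theta(f)$ to $fI$, and each cross commutator to a cross commutator or zero. Replacing the placeholders accordingly gives a small derivation of $f$ over $K$.

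Finally, apply to its coefficients an $\mathbb F$-linear map $\pi:K\to\mathbb F$ with $\pi(1)=1$. The result is still a derivation, because $f$ and the axioms are defined over $\mathbb F$. It has a small ABP over $\mathbb F$: replace each constant by its multiplication matrix on $K$, and use the vector $1$ and the functional $\pi$ at the two ends. ∎

## References

[ACM] V. Arvind, A. Chatterjee, P. Mukhopadhyay. Trading determinism for noncommutativity in Edmonds' problem. arXiv:2404.07986, 2024.

[B] S. Buss. Polynomial size proofs of the propositional pigeonhole principle. *J. Symbolic Logic* 52, 1987.

[BC] S. Buss, P. Clote. Cutting planes, connectivity, and threshold logic. *Arch. Math. Logic* 35, 1996.

[BIKPRS] S. Buss, R. Impagliazzo, J. Krajíček, P. Pudlák, A. Razborov, J. Sgall. Proof complexity in algebraic systems and bounded depth Frege systems with modular counting. *Comput. Complexity* 6, 1996/97.

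[CCGM] A. Chatterjee, P. Chatterjee, U. Ghosal, P. Mukhopadhyay. Quasi-polynomial Frege simulation of IPS beyond noncommutativity. ECCC TR26-166, September 2026; revised October 2026.

[CF] S. Cook, L. Fontes. Formal theories for linear algebra. *Logical Methods in Computer Science* 8(1:25), 2012.

[G] V. Glushkov. The abstract theory of automata. *Russian Math. Surveys* 16, 1961.

[GP] J. Grochow, T. Pitassi. Circuit complexity, proof complexity, and polynomial identity testing: the Ideal Proof System. *J. ACM* 65, 2018.

[HT] P. Hrubeš, I. Tzameret. The proof complexity of polynomial identities. *CCC*, 2009.

[HW] P. Hrubeš, A. Wigderson. Non-commutative arithmetic circuits with division. *Theory of Computing* 11, 2015.

[IQS] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam. Constructive non-commutative rank computation is in deterministic polynomial time. *Comput. Complexity* 27, 2018.

[LTW] F. Li, I. Tzameret, Z. Wang. Characterizing propositional proofs as noncommutative formulas. *SIAM J. Comput.* 47, 2018. Preliminary version in *CCC*, 2015; arXiv:1412.8746.

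[N] N. Nisan. Lower bounds for non-commutative computation. *STOC*, 1991.

[R] R. Reckhow. *On the lengths of proofs in the propositional calculus.* PhD thesis, University of Toronto, 1976.

[RS] R. Raz, A. Shpilka. Deterministic polynomial identity testing in non-commutative models. *Comput. Complexity* 14, 2005.

[S] M.-P. Schützenberger. On the definition of a family of automata. *Information and Control* 4, 1961.

[W] J. Worrell. Revisiting the equivalence problem for finite multitape automata. *ICALP*, 2013.
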